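\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\Af}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Kc}{\mathcal K}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GLt}{\widetilde{\mathrm{GL}}{}^+(2,\RR)}

\begin{document}

\title[The period domain of an elliptic surface]{The period domain for stability conditions: Elliptic surfaces with infinite fundamental group}
\author{Claude}
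\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a relatively minimal elliptic surface whose base orbifold has infinite fundamental group. The Picard number, the singular fibers and the multiple fibers are arbitrary. We prove the analogue for $X$ of Bridgeland's theorem on K3 surfaces: the distinguished component of $\Stab(X)$ is a regular covering of an explicit period domain. Modulo $\GLt$, the geometric chamber is convex. When $X$ has a section, the period domain is determined by the nef cone of $X$ and the relative Fourier--Mukai transforms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The model for what one would like to know about a stability manifold is Bridgeland's theorem on K3 surfaces \cite{Br08}. It says that the component $\Stab^\dagger(X)$ containing the geometric stability conditions is tiled by copies of the geometric chamber, and that it covers a period domain from which the root hyperplanes have been removed. The proof rests on Mukai's inequality $\chi(E,E)\le 2$ for stable objects, and hence on the triviality of the canonical bundle. In this article we prove a theorem of the same kind for a large class of surfaces of Kodaira dimension one.

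\subsection{Finding the period domain}
Lo and Martinez \cite{LM} studied the equation $\Phi\cdot\sigma=\sigma'\cdot g$, where $\Phi$ is the relative Fourier--Mukai transform of a Weierstra\ss\ surface and $g\in\GLt$. They solved it for $\sigma$ of large volume. They also observed that $\Phi$ can produce geometric stability conditions whose existence the Bogomolov inequality does not explain. This leads to the following problem.

\begin{prob}\label{prob}
Let $\pi\colon X\to Y$ be a relatively minimal complex projective elliptic surface. Which central charges occur in $\Stab^\dagger(X)$, and how is $\Stab^\dagger(X)$ assembled from its geometric chamber?
\end{prob}

Let $m_1,m_2,\dots$ be the multiplicities of the multiple fibers. We solve Problem \ref{prob} whenever
\begin{equation}\tag{$\ast$}\label{inf}
2g(Y)-2+\sum_i\Bigl(1-\frac1{m_i}\Bigr)\ge0 .
\end{equation}
If $\chi(\OO_X)>0$, this says precisely that $\pi_1(X)$ is infinite \cite[Ch.~II]{FM}.

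\subsection{Relations to other work}\

\textbf{Geometric stability conditions.} Dell \cite{De}, extending Fu--Li--Zhao \cite{FLZ}, describes the geometric chamber of any surface by means of its Le Potier function. This function is a supremum over all slope semistable sheaves and is usually unknown. Under \eqref{inf} we reduce it, locally, to finitely many linear inequalities.

\textbf{Elliptic surfaces.} The action of relative Fourier--Mukai transforms on $\Stab(X)$ is studied in \cite{Lo,LM,Yo}. Dutta and Vilches \cite[Theorem C]{DV} prove that every stability condition is geometric if $g(Y)\ge1$ and all fibers are integral. This leaves the question of which central charges occur, and it fails as soon as there is a reducible fiber.

\textbf{Walls.} The walls we meet are those of type $(C_k)$ in \cite[Theorem 12.1]{Br08}. Tramel and Xia \cite{TX} constructed such walls on other surfaces. We show that under \eqref{inf} there are no others.

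\subsection{Main results and applications}
Write $e=\chi(\OO_X)$. Let $F$ be a smooth fiber and $f$ its class. For $v=(r,c_1,\ch_2)$ in $\Lambda=K_{\rm num}(X)$, put
\[
d=f\cdot c_1,\qquad u=(r,d),\qquad v^2=-\chi(v,v)=c_1^2-2r\,\ch_2-er^2 .
\]
Let $\Af$ be the real affine space of central charges with $Z(\OO_x)=-1$ and $Z(\OO_F)=i$. Its elements are
\begin{equation}\label{Z}
Z=-\ch_2+B\cdot c_1+ar+i(\omega\cdot c_1-\beta r),\qquad \omega\cdot f=1,\quad B\cdot f=0 .
\end{equation}
We call $Z$ \emph{positive} if $v^2$ is negative definite on $\ker Z\subset\Lambda_\RR$. We attach to $Z$ the quadratic form
\[
Q_Z(v)=r\,\Re Z(v)+d\,\Im Z(v).
\]

A curve is \emph{horizontal} if it is integral and dominates $Y$. A sheaf is \emph{generically stable} if it is torsion-free and its restriction to the generic fiber is stable over the field $\CC(Y)$. Let $\Tc\subset\Lambda$ consist of the classes of the generically stable sheaves and of the structure sheaves of the horizontal curves. This set does not depend on a polarization. The letter $\Gamma$ always denotes a component of a reducible fiber. Define
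\[
\Dc=\{Z\in\Af:\ Z\text{ is positive},\ \ Q_Z(v)>0\text{ for all }v\in\Tc,\ \ \omega\cdot\Gamma\ge0\text{ for all }\Gamma\},
\]
and let $\Dc^\circ\subset\Dc$ be the subset where all $\omega\cdot\Gamma>0$. We will see that only classes in $\Tc$ with $v^2<0$ matter, and locally only finitely many of those.

A \emph{root} is a class $\delta=(0,\alpha,k)$, where $k\in\ZZ$ and $\alpha$ is an integral combination of components of one fiber with $\alpha^2=-2$. Let $\Tw(X)$ be the group generated by the spherical twists $T_{\OO_\Gamma(j)}$. Let $W$ be its image in $\mathrm{GL}(\Lambda)$ and $\Tw_0(X)$ the kernel. The period domain is
\[
\Omega(X)=(W\cdot\Dc)\setminus\bigcup_{\delta\text{ a root}}\{Z(\delta)=0\}.
\]
Finally, let $U$ be the set of geometric stability conditions with $Z\in\Af$ for which the skyscraper sheaves have phase $1$. Let $\Sigma$ be the connected component of $\{\sigma\in\Stab(X):Z_\sigma\in\Af\}$ containing $U$.

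\begin{thm}\label{main}
Let $X$ be a relatively minimal elliptic surface satisfying \eqref{inf}.
\begin{enumerate}
\item The central charge identifies $U$ with the open convex set $\Dc^\circ$.
\item We have $\Stab^\dagger(X)\cong\Sigma\times\GLt$ and $\Sigma=\bigcup_{g\in\Tw(X)}g\overline U$.
\item The central charge defines a regular covering $\Sigma\to\Omega(X)$, and $\Tw_0(X)$ acts transitively on its fibers.
\end{enumerate}
\end{thm}

If $X$ has a section $\Theta$, no knowledge of sheaves is needed to write down $\Omega(X)$. Let $\Kc$ be the orbit, under the group generated by the reflections in the curves $\Gamma$, of the set of big and nef classes that are positive on every horizontal curve. Let $\mathrm{FM}(X)$ be the group generated by $\Tw(X)$, by $-\otimes\OO(\Theta)$, and by the relative Fourier--Mukai transform. It acts on $\Af$ after renormalization (see Section \ref{sec:FM}).

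\begin{thm}\label{section}
Suppose that $X$ has a section and $g(Y)\ge1$. Then $\mathrm{FM}(X)$ preserves $\Stab^\dagger(X)$. A central charge $Z\in\Af$ lies in $\Omega(X)$ if and only if it is positive, vanishes on no root, and satisfies $\omega(\Psi Z)\in\Kc$ for all $\Psi\in\mathrm{FM}(X)$.
\end{thm}

For a Weierstra\ss\ surface there are no roots and $\Kc$ is the ample cone. Together with \cite{DV}, Theorem \ref{section} then determines the whole of $\Stab(X)$ (Corollary \ref{weier}).

The proof of Theorem \ref{main} goes as follows.
\begin{itemize}
\item[\textbf{Step 1}.] Summation by parts shows that positivity of $Q_Z$ on slope semistable sheaves is equivalent to its positivity on generically stable sheaves. This gives the geometric chamber.
\item[\textbf{Step 2}.] We extend the inequality to Bridgeland stable objects. Restricting to a smooth fiber, we deduce a substitute for Mukai's inequality, namely $\chi(E,E)\le2+C|Z(E)|^2$. The constant stays bounded as $\omega\cdot\Gamma\to0$.
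\item[\textbf{Step 3}.] We show that the boundary of $U$ lies over the faces $\omega\cdot\Gamma=0$ of $\Dc$, and we cross these faces by spherical twists.
\end{itemize}

Some hypothesis like \eqref{inf} is necessary: an elliptic K3 surface has further walls, coming from sections and spherical bundles. When \eqref{inf} fails, we only prove that $\Dc^\circ$ is contained in the geometric chamber. We do not address whether $\Sigma$ is simply connected, or $\Stab(X)$ connected, in the presence of reducible fibers.

The paper is organized as follows. Section 2 lists the known results that we use. Sections 3, 4 and 5 carry out the three steps. Section 6 proves Theorem \ref{section} and treats Weierstra\ss\ surfaces.

\section{Preliminaries}

\subsection{Elliptic surfaces}
Let $m_iF_i$ be the multiple fibers. The canonical bundle formula reads
\[
\omega_{X/Y}=\pi^*L\otimes\OO(M),\qquad \deg L=e,\quad M=\textstyle\sum(m_i-1)F_i,\quad \pi_*\OO(M)=\OO_Y .
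\]
In particular $K_X\equiv\kappa f$ for some $\kappa\in\mathbb Q$.

Suppose that \eqref{inf} holds. Then there is a Galois cover $Y'\to Y$ with $g(Y')\ge1$, branched exactly under the multiple fibers and with indices $m_i$. The normalized pullback $\pi'\colon X'\to Y'$ comes with an \'etale Galois map $p\colon X'\to X$. We draw two consequences.

First, every horizontal curve has positive geometric genus, because a map from $\mathbb P^1$ would lift to $X'$.

Second, for every $t\in\mathbb Q$ there is a bundle $\mathcal W_t$, with $\ch(\mathcal W_t)$ proportional to $(1,tf,0)$, that is slope semistable for every rational polarization. Indeed, $Y'$ carries semistable bundles $V$ of every rational slope, and we take $p_*\pi'^*V$. Its pullback to $X'$ comes from a semistable bundle on $Y'$, and so is semistable on every smooth horizontal curve. Tensoring by $\mathcal W_t$ preserves slope semistability \cite[Theorem 3.1.4]{HL}. Projectively flat bundles are used in a similar way in \cite{LR,De}.

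\subsection{Bridgeland stability conditions}\label{standard}
All stability conditions have the support property on $\Lambda$: there is a constant $C$ with $\|v(E)\|\le C|Z(E)|$ for semistable $E$. We write $\Pc_\sigma$ for the slicing and $m_\sigma$ for the mass. We use the following standard facts \cite{Br07,Ba}, \cite[\S9]{Br08}, \cite[Proposition 3.3]{Ik}.
\begin{itemize}
\item The constant $C$ can be chosen locally uniformly. A ball about $Z_\sigma$, of radius depending only on $C$, lifts to $\Stab(X)$.
\item Semistability is closed. Stability is open, uniformly for the objects of a fixed class. In a neighborhood of $\sigma_0$ depending only on the class, stability of $E\in\Pc_{\sigma_0}(\phi)$ can be tested on its subobjects in $\Pc_{\sigma_0}(\phi)$.
\item The mass and the maximal phase $\phi^+$ of an object are continuous. Along a compact real analytic path, the classes of its Harder--Narasimhan (HN) factors change at only finitely many points.
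\item The mass is subadditive in exact triangles.
\end{itemize}

\subsection{Geometric stability conditions}
A stability condition is \emph{geometric} if all skyscraper sheaves are stable of the same phase. We write $\mu_\omega=\omega\cdot c_1/r$.

\begin{thm}[{\cite[\S5]{De}}]\label{dell}
Every geometric stability condition lies in $U\cdot\GLt$, and an element of $U$ is determined by its central charge. The charge \eqref{Z} occurs in $U$ if and only if $\omega$ is ample and
\[
a>\limsup_{\mu\to\beta}\Bigl\{\frac{\ch_2(E)-B\cdot c_1(E)}{r(E)}:\ E\text{ is $\mu_\omega$-semistable of slope }\mu\Bigr\}.
\]
The heart is then the tilt of $\mathrm{Coh}(X)$ at $\mu_\omega=\beta$. The set $U$ is connected.
\end{thm}

Thus objects of the heart are complexes in degrees $-1,0$ with torsion-free $\mathcal H^{-1}$. If $E$ is $\mu_\omega$-semistable of slope $\beta$, then $E[1]\in\Pc_\sigma(1)$.

\subsection{Two quadratic forms}\label{forms}
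The form $v^2$ has signature $(2,\rho(X))$; it is the Mukai pairing used in \cite{Yo}. If $Z$ is positive, then $\Re Z$ and $\Im Z$ are dual to a basis of a positive plane, so $\omega^2>0$.

Put $Nv=(0,rf,d)$, the class of $v\otimes\OO_F$. Then $Z(Nv)=-d+ir$, so
\begin{equation}\label{Q}
Q_Z(v)=\Im\bigl(Z(Nv)\overline{Z(v)}\bigr),\qquad Q_Z(v+tNv)=Q_Z(v),\qquad |Q_Z(v)|\le|u|\,|Z(v)| .
\end{equation}
Forms of this shape were introduced by Liu \cite{Liu} for products with a curve.

Let $\Pi\subset\Lambda_\RR$ be the plane spanned by $[\OO_F]$ and $[\OO_x]$. Adding $[\OO_F]$ to $v$ increases both $2Q_Z(v)$ and $v^2$ by $2d$. Adding $[\OO_x]$ decreases both by $2r$. Hence
\[
n_Z(v):=2Q_Z(v)-v^2
\]
is a form on $\overline\Lambda=\Lambda_\RR/\Pi$. It equals $-v^2$ on $\ker Z\cong\overline\Lambda$. So $Z$ is positive if and only if $n_Z$ is positive definite. By the Hodge index theorem, $n_Z$ is always positive definite on the subspace $u=0$ of $\overline\Lambda$. Both $Q_Z$ and $n_Z$ depend affinely on $Z$.

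For a real binary form $q=q_0r^2+2q_1rd+q_2d^2$, put
\[
Z^q=Z+(q_0r+q_1d)+i(q_1r+q_2d)\in\Af .
\]
Then $Q_{Z^q}=Q_Z+q$ and $n_{Z^q}=n_Z+2q$, and $Z^q$ agrees with $Z$ on classes with $u=0$. For $t\in\RR$ we write $Z^t$ when $q=t|u|^2$.

\section{The geometric chamber}

The first lemma is well known when rank and fiber degree are coprime \cite{Br98}.

\begin{lem}\label{euler}
A generically stable sheaf $G$ of rank $r$ satisfies $\chi(G,G)\le er$.
\end{lem}

\begin{proof}
Passing to the double dual does not decrease $\chi(G,G)$, so we may assume that $G$ is locally free. Let $K=\CC(Y)$. The endomorphisms of $G$ on the generic fiber form a division algebra $K'$ of finite dimension $n$ over $K$. By Tsen's theorem, $K'$ is a field. Since $K$ is algebraically closed in $\CC(X)$, the ring $K'\otimes_K\CC(X)$ is a field. It acts on the generic stalk of $G$. So $n$ divides $r$, and the trace on $G$ restricts to $(r/n)\mathrm{Tr}_{K'/K}$.

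Put $\mathcal A=\pi_*\mathcal End\,G$ and $\mathcal B=\pi_*(\mathcal End\,G\otimes\OO(M))$. Both have rank $n$. Relative duality gives $(R^1\pi_*\mathcal End\,G)^\vee\cong\mathcal B\otimes L$. Discarding the torsion of $R^1\pi_*$, we get
\[
\chi(G,G)\le\chi(\mathcal A)-\chi\bigl((\mathcal B\otimes L)^\vee\bigr)=\deg\mathcal A+\deg\mathcal B+ne .
\]
The trace pairing $\mathcal A\otimes\mathcal B\to\pi_*\OO(M)=\OO_Y$ is generically perfect. Hence $\deg\mathcal A+\deg\mathcal B\le0$, and we conclude since $e\ge0$.
\end{proof}

Let $\Dc^+$ be the set of positive $Z\in\Af$ with $Q_Z>0$ on $\Tc$. We call $\epsilon>0$ a \emph{gap} for $Z$ if $Q_{Z'}\ge\epsilon|u|^2$ on $\Tc$ for all $Z'$ in a neighborhood of $Z$.

\begin{lem}\label{finite}
Near any positive central charge, $\Dc^+$ is cut out by finitely many of the inequalities $Q_Z(v)>0$. The set $\Dc^+$ is open and convex, and each of its points has a gap. For every $Z\in\Af$ we have $Z^t\in\Dc^+$ for $t\gg0$.
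\end{lem}

\begin{proof}
A horizontal curve $D$ has $D^2\ge-2-\kappa f\cdot D$ by adjunction. With Lemma \ref{euler}, this gives a constant $c_0$ such that $v^2\ge-c_0|u|$ on $\Tc$.

Fix a norm on $\overline\Lambda$ with $\|\bar v\|\ge|u|$. Near a positive central charge we have $n_Z(v)\ge4c\|\bar v\|^2$ for some $c>0$. As $2Q_Z(v)=n_Z(v)+v^2$, we get $Q_Z(v)\ge c|u|^2$ for all $v\in\Tc$ with $\|\bar v\|\ge c_0/2c$. Only finitely many $\bar v$ remain. For each of them it suffices to consider one class of $\Tc$ for which the integer $v^2$ is least. This proves finiteness, openness and the existence of gaps.

Convexity holds because $Q_Z$ and $n_Z$ are affine in $Z$. For the last claim, $Z^t$ is positive for large $t$, and increasing $t$ further takes care of the finitely many remaining inequalities.
\end{proof}

\begin{lem}\label{density}
Let $Z\in\Af$ and $c\ge0$. If $Q_Z\ge c\,r|u|$ on all generically stable sheaves, then $n_Z\ge2c|r||u|$ on $\overline\Lambda$.
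\end{lem}

\begin{proof}
By \cite[Theorem 1.1]{Br98}, a generically stable sheaf with invariants $(r,c_1,c_2)$ exists whenever $r>1$ is coprime to $f\cdot c_1$ and $v^2\ge-e$. Raising $c_2$ by one raises $v^2$ by $2r$. So for any such $r$ and $c_1$ we can arrange $v^2<2r$, and then $n_Z(v)>2c\,r|u|-2r$. Let $r$ run through large primes. The classes $c_1/r$ with $r\nmid f\cdot c_1$ approximate any element of $\mathrm{NS}(X)_\RR$. Dividing by $r^2$ and passing to the limit proves the claim for $r=1$. The general case follows by homogeneity and continuity.
\end{proof}

The comparison of slope stability with stability on the generic fiber goes back to Friedman \cite{Fr} and Moriwaki \cite{Mo}. The version we need is symmetric in the two notions.

\begin{lem}\label{abel}
Let $Z\in\Af$ have $\omega$ ample, and let $h\colon\RR^2\to\RR$ be a function that is subadditive on the half-plane $r>0$. Then $Q_Z\ge r\,h(u)$ holds for all $\mu_\omega$-semistable torsion-free sheaves if and only if it holds for all generically stable sheaves.
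\end{lem}

We will use $h=\epsilon|u|^2/r$ and $h=c|u|$ on that half-plane.

\begin{proof}
Let $E$ have a filtration with torsion-free factors $E_1,\dots,E_k$, where $E_1\subset E$. Write $x=d/r$ and $\mu=\mu_\omega$ for the two slopes of $E$, and $x_j,\mu_j$ for those of $E_j$. Since $Q_Z/r=\Re Z+x\Im Z$, we have
\begin{equation}\label{cov}
\frac{Q_Z(E)}{r}-\sum_j\frac{Q_Z(E_j)}{r_j}=-\sum_jr_j(x_j-x)(\mu_j-\mu).
\end{equation}

Suppose that $E$ is $\mu_\omega$-semistable. Refine its HN filtration on the generic fiber to one with stable factors, and saturate. Then the $x_j$ are non-increasing, and $S_j=\sum_{l\le j}r_l(\mu_l-\mu)\le0$. So the right side of \eqref{cov}, which equals $-\sum_{j<k}(x_j-x_{j+1})S_j$, is nonnegative.

If $E$ is generically stable, take its HN filtration for $\mu_\omega$ and exchange the roles of $x$ and $\mu$. In both cases $Q_Z(E)/r\ge\sum_jh(u_j)\ge h(u)$.
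\end{proof}

\begin{prop}\label{geom}
Every $Z\in\Dc^\circ$ is the central charge of an element of $U$. If \eqref{inf} holds, every element of $U$ has its central charge in $\Dc^\circ$.
\end{prop}

\begin{proof}
Let $Z\in\Dc^\circ$ have gap $\epsilon$. For a horizontal curve, $Q_Z(\OO_D)=(f\cdot D)(\omega\cdot D)$. So $\omega$ is positive on all curves. As $\omega^2>0$, it is ample by the Nakai criterion for real classes.

Let $E$ be $\mu_\omega$-semistable of slope $\mu$ close to $\beta$. Let $Z'$ be obtained from $Z$ by replacing $\beta$ with $\mu$. Lemma \ref{abel} gives $r\Re Z(E)=Q_{Z'}(E)\ge\epsilon r^2$. Hence the limit superior in Theorem \ref{dell} is at most $a-\epsilon$, which proves the first claim.

Now assume \eqref{inf}, and let $\sigma\in U$ have $\omega$ and $\beta$ rational. If $E$ is $\mu_\omega$-semistable, choose $t$ such that $E\otimes\mathcal W_t$ has slope $\beta$. Then $Z(E\otimes\mathcal W_t)>0$, and so $Q_Z(E)>0$ by \eqref{Q}. By Lemmas \ref{abel} and \ref{density} and the ampleness of $\omega$, we obtain $Q_Z\ge0$ on $\Tc$ and $n_Z\ge0$.

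The image of $U$ is open in $\Af$, so these two inequalities hold on all of it by continuity. Applying them to $Z^{-t}$ for small $t>0$ shows that $Z\in\Dc^\circ$.
\end{proof}

This proves Theorem \ref{main}(1).

\section{Estimates for stable objects}

In this section $\sigma\in U$ has central charge $Z\in\Dc^\circ$, and $\epsilon$ is a gap for $Z$. We do not assume \eqref{inf}. If $v=\sum v_j$ and $Z(v_j)=t_jZ(v)\neq0$ with $t_j>0$, then the definition of $Q_Z$ gives
\begin{equation}\label{JH}
Q_Z(v)=\sum_jQ_Z(v_j)/t_j .
\end{equation}

\begin{prop}\label{Qbound}
Every $\sigma$-semistable object satisfies $Q_Z\ge\epsilon|u|^2$, and hence $|Z|\ge\epsilon|u|$.
\end{prop}

\begin{proof}
We follow the induction of \cite[Theorem 6.13]{MS}. Put $R=Q_Z-\epsilon|u|^2$. For $s\ge0$, let $\tau_s\in U$ have central charge $Z+sr$. All the $\tau_s$ have the same heart. We can write $R=Q_{Z+sr}-q(u)$ with $q=sr^2+\epsilon|u|^2$. By \eqref{JH} and the convexity of $q$, a $\tau_s$-semistable object has $R\ge0$ as soon as its stable factors do.

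Suppose that $\omega$ and $\beta$ are rational. We show that $R(E)\ge0$ for all $s\ge0$ and all $\tau_s$-stable $E$ in the heart, by induction on the discrete quantity $\Im Z(E)$. If $\Im Z(E)>0$ and $E$ becomes strictly semistable for a larger $s$, its stable factors have smaller $\Im Z$, and we are done.

Otherwise $E$ is semistable for all $s\gg0$. By \cite[Lemma 6.18]{MS} there are three cases.
\begin{itemize}
\item $E$ is a $\mu_\omega$-semistable torsion-free sheaf. Then Lemma \ref{abel} applies.
\item $E$ is a torsion sheaf. Then $R(E)=d\,(\omega-\epsilon f)\cdot c_1\ge0$, since $\omega-\epsilon f$ is nef.
\item $G=\mathcal H^{-1}(E)$ is $\mu_\omega$-semistable and $\mathcal H^0(E)$ has finite length $l$. Then $R(E)=R(G)+l\,r(G)\ge0$.
\end{itemize}
For real $\omega$ and $\beta$, the inequality follows for stable objects by openness of stability, and then for semistable objects as above. The last claim follows from \eqref{Q}.
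\end{proof}

For $t\in\RR$, the charge $Z_t=Z\circ(1-tN)$ has the same $\omega$ and the same form $Q$ as $Z$. So it lies in $\Dc^\circ$, has gap $\epsilon$, and defines $\sigma_t\in U$. If $\mathcal L$ is a line bundle numerically equivalent to $tf$, then $\sigma\otimes\mathcal L=\sigma_t$ by Theorem \ref{dell}. The monotonicity in the next lemma is of the kind exploited by Li \cite{Li}.

\begin{lem}\label{twist}
Let $E$ be a nonzero object.
\begin{enumerate}
\item The function $\phi^+_{\sigma_t}(E)$ is non-increasing in $t$, and $m_{\sigma_t}(E)\le\exp(|t|/\epsilon)\,m_\sigma(E)$.
\item If $E$ is $\sigma$-stable with $u\ne0$, its phase is strictly decreasing near $t=0$.
\item If $E$ is $\sigma$-stable with $u=0$, it is $\sigma_t$-stable of the same phase for all $t$.
\item Let $E$ be a pure one-dimensional sheaf on a fiber whose nonzero proper subsheaves have smaller $Z$-phase. Then $E$ is $\sigma$-stable.
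\end{enumerate}
\end{lem}

\begin{proof}
For the class $v$ of a $\sigma_t$-semistable object, Proposition \ref{Qbound} gives
\[
\Bigl|\frac{d}{dt}\log Z_t(v)\Bigr|=\frac{|u|}{|Z_t(v)|}\le\frac1\epsilon,\qquad
\frac{d}{dt}\arg Z_t(v)=-\frac{Q_Z(v)}{|Z_t(v)|^2}\le-\frac{\epsilon|u|^2}{|Z_t(v)|^2}.
\]
Applying this to the HN factors of $E$ proves (1) and (2).

For (3), move $t$ away from $0$ and suppose that $E$ first becomes strictly semistable at $t_0$. By \eqref{JH} and Proposition \ref{Qbound}, all its stable factors have $u=0$. Their phases are therefore constant near $t_0$. So $E$ was strictly semistable slightly earlier, a contradiction.

For (4), we have $E(F)\cong E$. So $\phi^+_{\sigma_t}(E)$ is periodic, and hence constant by (1). Let $A\subset E$ be a stable subobject of maximal phase. If $u(A)\ne0$, then by (2) its phase exceeds $\phi^+_{\sigma_t}(E)$ for small $t<0$, which is impossible. So $A$ has rank zero. It is then a subsheaf of $E$, and hence equals $E$.
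\end{proof}

We now come to the substitute for Mukai's inequality. Fix a positive integer $j>\kappa$.

\begin{prop}\label{mukai}
Let $E$ be $\sigma$-stable.
\begin{enumerate}
\item If $u\ne0$, then $\chi(E,E)\le1+j\bigl(1+\exp(1/\epsilon)\bigr)^2|Z(E)|^2$.
\item If $u=0$, then $E$ is supported on one fiber, and its class is a root or lies in $\Pi$.
\end{enumerate}
\end{prop}

\begin{proof}
The object $E$ is simple, has no negative self-extensions, and has cohomology in two adjacent degrees. So $\mathrm{Ext}^k(E,E)=0$ for $k>3$, and Serre duality gives
\[
\chi(E,E)\le1+\hom(E,E(K_X)).
\]

(1) By Lemma \ref{twist}(1) and (2), $\phi^+_\sigma(E(K_X-jF))=\phi^+_{\sigma_{j-\kappa}}(E)<\phi_\sigma(E)$. So $\Hom(E,E(K_X-jF))=0$. Both $K_X$ and $\OO(F)$ are trivial on $F$. Adding $F$ one copy at a time, we obtain
\[
\hom(E,E(K_X))\le j\,\hom_F(E|_F,E|_F),
\]
where $E|_F$ is the derived restriction.

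On the elliptic curve $F$, the complex $E|_F$ is a direct sum of shifts of semistable sheaves $G_k$, and $Z(G_k)=-\deg G_k+i\operatorname{rk}G_k$. Both $\hom(G_k,G_l)$ and $\mathrm{ext}^1(G_k,G_l)$ are at most $|Z(G_k)||Z(G_l)|$. For different slopes this is Riemann--Roch. For equal slopes, both are bounded by the product of the Jordan--H\"older lengths. Therefore
\[
\hom_F(E|_F,E|_F)^{1/2}\le\sum_k|Z(G_k)|\le m_\sigma(E\otimes\OO_F)\le m_\sigma(E)+m_\sigma(E(-F)),
\]
and Lemma \ref{twist}(1) finishes the proof.

(2) By Lemma \ref{twist}(3), the objects $E(K_X)$ and $E(-F)$ are stable of the same phase as $E$. So $\chi(E,E)\le2$, and the natural map $E(-F)\to E$ is zero or an isomorphism. Neither is possible if the support of $E$ dominates $Y$. Since $E$ is indecomposable, it is supported on a single fiber. The components of this fiber span an even negative semidefinite lattice with radical contained in $\RR f$. As $-c_1^2=\chi(E,E)\le2$, the claim follows.
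\end{proof}

\begin{cor}\label{limit}
Every $Z_0\in\Dc$ that vanishes on no root is the central charge of a stability condition in $\overline U$.
\end{cor}

\begin{proof}
Choose a small ball $V\subset\Dc^+$ about $Z_0$ whose points have a common gap $\epsilon$. The set $V\cap\Dc^\circ$ is convex and has $Z_0$ in its closure. Let $\sigma\in U$ have central charge $Z\in V$, and let $v$ be the class of a $\sigma$-stable object.

The forms $n_Z(v)+|Z(v)|^2$ are uniformly positive definite on $\Lambda_\RR$, and $n_Z(v)=2Q_Z(v)+\chi(v,v)$. So \eqref{Q} and Propositions \ref{Qbound} and \ref{mukai} give
\[
\|v\|^2\le C\bigl(1+|Z(v)|^2\bigr)
\]
with $C$ independent of $\sigma$. In particular, only finitely many $v$ occur with $|Z(v)|\le1$. Those with $u\ne0$ have $|Z(v)|\ge\epsilon$. Those with $u=0$ have $Z_0(v)\neq0$, by Proposition \ref{mukai}(2).

After shrinking $V$, the support constant is therefore uniform over $V\cap\Dc^\circ$. So a ball containing $Z_0$ lifts to $\Stab(X)$ through a point of $U$. By convexity, this lift agrees with $U$ over $\Dc^\circ$.
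\end{proof}

\section{The boundary of the geometric chamber}

We now assume \eqref{inf}. Let $\sigma_0\in\overline U$ have central charge $Z_0$, slicing $\Pc_0$, and $\omega_0=\omega(Z_0)$. By Proposition \ref{Qbound}, openness of stability and \eqref{JH}, we have $Q_{Z_0}\ge0$ on $\sigma_0$-semistable objects. On $\Pc_0(1)$ we have $Q_{Z_0}=rZ_0$, and hence
\begin{equation}\label{rank}
r(A)\le0\quad\text{for all }A\in\Pc_0(1).
\end{equation}

\begin{lem}\label{torsion}
A torsion sheaf $G$ with $\Im Z_0(G)=0$ has a subsheaf $A\in\Pc_0(1)$ with $G/A\in\Pc_0(0)$.
\end{lem}

\begin{proof}
The sheaf $G$ lies in the heart of every $\sigma\in U$, so $G\in\Pc_0[0,1]$. Since $\Im Z_0(G)=0$, its HN filtration is a triangle $A\to G\to A'$ with $A\in\Pc_0(1)$ and $A'\in\Pc_0(0)$. For $\sigma\in U$ near $\sigma_0$, this is the truncation of $G$ at phase $1/2$. So it is an exact sequence in the heart of $\sigma$. Thus $A$ is a sheaf, and the kernel $\mathcal H^{-1}(A')$ of $A\to G$ is torsion-free. By \eqref{rank}, $A$ is torsion, so this kernel vanishes.
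\end{proof}

\begin{prop}\label{boundary}
We have $Z_0\in\Dc$.
\end{prop}

\begin{proof}
By the support property, there is $c>0$ such that $|Z|\ge c|u|$ on semistable objects for all $\sigma$ near $\sigma_0$. Take such a $\sigma\in U$ with $\omega$ and $\beta$ rational. A $\mu_\omega$-semistable sheaf of slope $\beta$ has $Q_Z=r|Z|\ge c\,r|u|$. Tensoring by the bundles $\mathcal W_t$ gives $Q_Z\ge c\,r|u|$ for every slope. By Lemma \ref{abel} the same holds for generically stable sheaves, and it persists in the limit $\sigma\to\sigma_0$.

Lemma \ref{density} now gives $n_{Z_0}\ge2c|r||u|$. Suppose that $v\in\overline\Lambda$ is a nonzero null vector of the semidefinite form $n_{Z_0}$. Then $u(v)\ne0$, and so $r(v)=0$. For $w$ of rank one we get
\[
t^2n_{Z_0}(w)=n_{Z_0}(v+tw)\ge2c|t|\,|u(v+tw)|,
\]
which fails for small $t\neq0$. So $Z_0$ is positive.

The class $\omega_0$ is nef. It remains to exclude a horizontal curve $D$ with $\omega_0\cdot D=0$. Its normalization $\nu\colon\widetilde D\to D$ has positive genus. So for any $\eta>0$ there is a semistable bundle $V$ on $\widetilde D$ such that $G=\nu_*V$ has $|Z_0(G)|<\eta\operatorname{rk}V$. Take $A\subset G$ as in Lemma \ref{torsion}. If $A=0$, then $G$ is $\sigma_0$-semistable. Otherwise $A$ has rank $k\ge1$ along $D$, and semistability of $V$ gives $-\eta k<Z_0(A)<0$. In either case, some $\sigma_0$-semistable object has $c_1=kD$ and $|Z_0|<\eta k$ for some $k\geq1$. For small $\eta$ this contradicts the support property.
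\end{proof}

\begin{prop}\label{wall}
Suppose that $\omega_0\cdot\Gamma=0$ for exactly one $\Gamma$, and that $Z_0(\OO_\Gamma(k))>0>Z_0(\OO_\Gamma(k+1))$. Then every $\sigma\in\Sigma$ near $\sigma_0$ with $\omega\cdot\Gamma<0$ lies in $T_{\OO_\Gamma(k+1)}U$.
\end{prop}

\begin{proof}
By Lemma \ref{torsion}, the objects $S_0=\OO_\Gamma(k)[1]$ and $S_1=\OO_\Gamma(k+1)$ lie in $\Pc_0(1)$. So do all the $\OO_x$. Let $A$ be a stable factor of one of these objects. By \eqref{rank} it has rank zero, so $Q_{Z_0}(A)=0$.

By Proposition \ref{boundary}, $Z_0$ has a gap. The object $A$ remains stable at nearby points of $U$, so Proposition \ref{Qbound} forces $u(A)=0$. By Proposition \ref{mukai}(2), $A$ or $A[-1]$ is a stable sheaf on a fiber. Its first Chern class is orthogonal to $\omega_0$ and has square $0$ or $-2$, so it is $0$ or $\Gamma$. Thus $A$ is one of
\[
\OO_x,\qquad\OO_\Gamma(l)\ \ (l\ge k+1),\qquad\OO_\Gamma(l)[1]\ \ (l\le k).
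\]
Among these, only $S_0$ and $S_1$ have mass less than $1$. Comparing masses and first Chern classes, we see that $S_0$ and $S_1$ are $\sigma_0$-stable, and that $\OO_x$ is $\sigma_0$-stable for $x\notin\Gamma$.

The rest is as in \cite[\S12]{Br08}. Put $T=T_{S_1}$. For $x\notin\Gamma$ we have $T\OO_x=\OO_x$. For $x\in\Gamma$, applying $T$ to the triangle $\OO_\Gamma(k+2)\to\OO_x\to S_1[1]$ gives a non-split triangle
\[
S_0\to T\OO_x\to S_1 .
\]
If $\sigma$ is near $\sigma_0$ and $\omega\cdot\Gamma<0$, then $\phi_\sigma(S_0)<1<\phi_\sigma(S_1)$. So all the $T\OO_x$ are $\sigma$-stable of phase $1$, which means that $T^{-1}\sigma\in U$.
\end{proof}

We need a description of $W$. The twists $T_{\OO_\Gamma(-1)}$ fix $r$ and $\ch_2$ and act on $c_1$ by reflections. They generate a subgroup $W_{\rm aff}\subset W$, which is the product of the affine Weyl groups of the reducible fibers. By \cite[Lemma 4.15]{IU},
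\[
T_{\OO_\Gamma(l-1)}T_{\OO_\Gamma(l)}\cong-\otimes\OO(\Gamma).
\]
Hence $W$ is the semidirect product of $W_{\rm aff}$ with the group of tensor products by the line bundles $\OO(\sum a_\Gamma\Gamma)$. These tensor products belong to $\Tw(X)$, fix $\omega$, and preserve $U$ and $\Dc$.

The real hyperplanes $\omega\cdot\alpha=0$, for roots $(0,\alpha,k)$, form a locally finite arrangement in $\Af$. We call them \emph{walls}. The group $W_{\rm aff}$ acts simply transitively on the components of their complement. One of these components is the \emph{fundamental alcove}, where all $\omega\cdot\Gamma>0$.

\begin{proof}[Proof of Theorem \ref{main}(2) and (3)]
For each $\Gamma$ and $k$, there is a $\sigma_0$ as in Proposition \ref{wall}. To find it, choose $Z\in\Af$ on the corresponding facet of the fundamental alcove with $Z(\OO_\Gamma(k))=1/2$, replace it by $Z^t$ for $t\gg0$, and apply Corollary \ref{limit}. It follows that $\Tw(X)$ preserves $\Sigma$.

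\emph{The tiling.} Let $\Sigma^\circ\subset\Sigma$ be the part lying over the complement of the walls. By Propositions \ref{geom} and \ref{boundary}, $U$ is open and closed in $\Sigma^\circ$. So every $gU$ is a component of $\Sigma^\circ$.

The manifold $\Sigma$ is connected and locally homeomorphic to $\Af$. So any two components of $\Sigma^\circ$ are joined by a path that crosses finitely many walls, one at a time, and avoids the codimension two loci $Z(\delta)=0$. By Proposition \ref{wall}, all components are of the form $gU$. By local finiteness of the walls, $\Sigma=\bigcup g\overline U$.

\emph{The product decomposition.} Stable bundles on $F$ are semistable throughout $\Sigma$, by Lemma \ref{twist}(4) and because $\Tw(X)$ fixes them. By the support property, $Z|_\Pi$ therefore stays injective, with the same orientation, on the closure of $\Sigma\cdot\GLt$.

Near a point of this closure we can thus normalize central charges continuously, uniquely up to an even shift. So the open set $\Sigma\cdot\GLt$ is also closed, and it equals $\Stab^\dagger(X)$. For $x\in F$, the sheaf $\OO_x$ has phase $1$ throughout $\Sigma$. Hence $\Sigma$ meets each orbit only once. This proves (2).

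\emph{The image.} Suppose that $Z(\delta)=0$ at some point of $\Sigma$. Moving within this locus, we may assume that the point lies on only one wall. After applying an element of $\Tw(X)$, it lies in $\overline U$ and $\delta=\pm[\OO_\Gamma(l)]$. Every subsheaf of $\OO_\Gamma(l)$ then has $Z\ge0$. So Lemma \ref{torsion} gives $\OO_\Gamma(l)\in\Pc(0)$, which is absurd as its central charge is zero. Together with Proposition \ref{boundary} and Corollary \ref{limit}, this shows that the image of $\Sigma$ is $\Omega(X)$. In particular, $\Omega(X)$ is open.

\emph{The covering.} Suppose that $\sigma_1,\sigma_2\in U$, and that $g\sigma_1$ and $\sigma_2$ have the same central charge. Then $g$ preserves the fundamental alcove. So it acts on $\Lambda$ as some tensor product $g'\in\Tw(X)$. We get $g'\sigma_1=\sigma_2$, and $g\sigma_1=(gg'^{-1})\sigma_2$ with $gg'^{-1}\in\Tw_0(X)$. Thus $\Tw_0(X)$ is transitive on the fibers away from the walls.

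Two continuous sections over a ball coincide if they agree at one point. So any two sections over a ball in $\Omega(X)$ differ by an element of $\Tw_0(X)$, and $\Tw_0(X)$ is transitive on all fibers. The preimage of a ball admitting a section is then the disjoint union of the distinct translates of that section. This proves (3).
\end{proof}

We record one consequence. A point of $\Sigma$ over the closed fundamental alcove lies in $g\overline U$ for some $g$ preserving that alcove. Hence
\begin{equation}\label{alcove}
Z\in\Omega(X)\text{ and }\omega\cdot\Gamma\ge0\text{ for all }\Gamma\quad\Longrightarrow\quad Z\in\Dc .
\end{equation}

\section{Fourier--Mukai transforms and Weierstra\ss\ surfaces}\label{sec:FM}

Suppose that $X$ has a section $\Theta$ and that $g(Y)\ge1$. By \cite[Theorem 5.3]{Br98} and \cite[\S4]{BM}, there is a $Y$-linear autoequivalence $\Phi$ with the following two properties. It sends skyscraper sheaves to sheaves of class $(0,f,1)$ that are stable for a fixed polarization $H$. It acts on $u$ by $(r,d)\mapsto(r+d,d)$. This is the transform used in the definition of $\mathrm{FM}(X)$. Since $-\otimes\OO(\Theta)$ acts by $(r,d)\mapsto(r,r+d)$, the group $\mathrm{FM}(X)$ acts on $u$ through all of $\mathrm{SL}(2,\ZZ)$.

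Every $\Psi\in\mathrm{FM}(X)$ commutes with $N$, and so acts on $\Pi$ with determinant one. For $Z\in\Af$, let $\Psi Z$ be the unique element of $\Af$ in the $\mathrm{SL}(2,\RR)$-orbit of $Z\circ\Psi^{-1}$. By \eqref{Q},
\[
Q_{\Psi Z}(\Psi v)=Q_Z(v),\qquad n_{\Psi Z}(\Psi v)=n_Z(v).
\]
On classes of rank zero, $Q_Z=d\,(\omega\cdot c_1)$. So $Q_Z$ determines $\omega$, and therefore determines whether $Z\in\Dc$. It also follows that
\begin{equation}\label{omega}
\omega(\Psi(Z^q))=\omega(\Psi Z)+q(u_\Psi)f,\qquad\text{where }u_\Psi=\Psi^{-1}(0,1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{section}]
Take $Z\in\Af$ with $B=0$ and $\omega$ proportional to $H$. Let $\sigma\in U$ have central charge $Z^t$ with $t\gg0$. By Lemma \ref{twist}(4), all the $\Phi(\OO_x)$ are $\sigma$-stable of one phase. So $\Phi^{-1}\sigma$ is geometric. Hence $\mathrm{FM}(X)$ preserves $\Stab^\dagger(X)$ and $\Omega(X)$. The stated conditions are therefore necessary.

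Conversely, let $Z$ satisfy them. Acting by $W$, we may assume that $\omega\cdot\Gamma\ge0$ for all $\Gamma$. In the three-dimensional space of binary forms, consider the open convex set
\[
\Delta(Z)=\{q:Z^q\in\Dc\}.
\]
No $Z^q$ vanishes on a root, so $\Delta(Z)=\{q:Z^q\in\Omega(X)\}$ by \eqref{alcove}. We must show that $0\in\Delta(Z)$.

Suppose not. By Lemma \ref{finite}, there is $t\ge0$ such that $q=t|u|^2$ lies on the boundary of $\Delta(Z)$. The charge $Z^q$ is positive. So near $q$, the set $\Delta(Z)$ is a finite intersection of half-spaces, each bounding from below the value of the form at some primitive vector. Choose a facet through $q$. Let $u_0$ be its primitive vector, and let $q'$ be a nearby point in its relative interior. Then $q'(u_0)=q(u_0)\ge0$.

Choose $\Psi\in\mathrm{FM}(X)$ with $u_\Psi=u_0$. Composing with an element of $\Tw(X)$, we may assume that $\Psi Z$ lies in the closed fundamental alcove. Since $\Psi$ preserves $\Omega(X)$, it carries $\Delta(Z)$ to $\Delta(\Psi Z)$, by \eqref{alcove}. So near the image of $q'$, the set $\Delta(\Psi Z)$ is a single half-space, with primitive vector $(0,1)$.

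By Lemma \ref{finite}, some $v\in\Tc$ has $Q_{\Psi(Z^{q'})}(v)=0$. This class defines a supporting half-space, so $u(v)$ is proportional to $(0,1)$. Therefore $v$ comes from a horizontal curve $D$, and $\omega(\Psi(Z^{q'}))\cdot D=0$. By \eqref{omega}, $\omega(\Psi Z)\cdot D\le0$.

On the other hand, the closed alcove meets each $W_{\rm aff}$-orbit of classes $\omega$ only once. So the hypothesis $\omega(\Psi Z)\in\Kc$ says that $\omega(\Psi Z)$ itself is positive on all horizontal curves. This is a contradiction.
\end{proof}

\begin{cor}\label{weier}
Let $X$ be a relatively minimal elliptic surface satisfying \eqref{inf}.
\begin{enumerate}
\item If $X$ has no reducible fibers, then $\Stab^\dagger(X)\cong\Dc\times\GLt$ with $\Dc$ convex, and all its points are geometric.
\item If $X$ is a Weierstra\ss\ surface, then
\[
\Stab(X)\cong\{Z\in\Af:\ Z\text{ is positive and }\omega(\Psi Z)\text{ is ample for all }\Psi\in\mathrm{FM}(X)\}\times\GLt .
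\]
\end{enumerate}
\end{cor}

\begin{proof}
Without reducible fibers, $\Tw(X)$ is trivial and $\Dc=\Dc^\circ$. So (1) follows from Theorem \ref{main}. In (2) the fibers are integral and $g(Y)\ge1$, so every stability condition is geometric by \cite[Theorem C]{DV}. Now apply Theorem \ref{section}.
\end{proof}

As an illustration, let $X$ be a Weierstra\ss\ surface of Picard number two with $g(Y)\geq1$ and $e>0$. Then $n_Z$ is a binary form in $(r,d)$, and it determines $Z$ up to $Z\mapsto Z_t$. We have $\omega(\Psi Z)^2=n_Z(u_\Psi)$, and $\Theta+bf$ is ample exactly when its square exceeds $e$. So
\[
\Stab(X)\cong\RR\times\{\text{positive definite binary forms of minimum}>e\text{ on }\ZZ^2\setminus0\}\times\GLt .
\]
The middle factor is the interior of the Ryshkov polyhedron of reduction theory. Relative Fourier--Mukai transforms act on it by integral changes of variables.

\end{document}
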